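\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\N}{\mathbb N}
\newcommand{\sgns}{\{-1,1\}}
\DeclareMathOperator{\sh}{sh}

\title[Unfriendly partitions in bounded degree]
{Unfriendly partitions of bounded-degree Borel graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 03E15; Secondary 05C15, 28A05, 54H05}
\keywords{Unfriendly partition, Borel graph, Borel determinacy,
  measurable colouring, hyperfinite equivalence relation}

\begin{document}

\begin{abstract}
We settle the bounded-degree form of a question of Thomas: all Borel graphs
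of maximum degree at most $\Delta$ have Borel unfriendly partitions if and
only if $\Delta\le4$. For every $d\ge5$ there is a counterexample that is a
hyperfinite $d$-regular forest. We also construct a closed hyperfinite graph
of bounded degree with no Baire measurable unfriendly colouring, and with
none that is measurable for a suitable quasi-invariant probability. The
earlier counterexample of Pelayo-G\'omez has unbounded degree. Finally, a
locally finite measure-preserving graph shows that finite average degree
cannot be dropped from a theorem of Conley and Tamuz.
\end{abstract}

\maketitle

\section{Introduction}

A colouring $c\colon V(H)\to\sgns$ of a locally finite graph $H$ is
\emph{unfriendly at} a vertex $v$ if at least half of the neighbours of $v$
have colour $-c(v)$, that is, if
\begin{equation}\label{eq:unfriendly}
  c(v)\sum_{w\in N_H(v)}c(w)\le0.
\end{equation}
It is \emph{unfriendly} if this holds at all vertices, and its colour classes
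are then called an \emph{unfriendly partition}.

Such a colouring always exists, by maximum cuts and compactness \cite{AMP90}.
Thomas asked whether it can be taken Borel when $H$ is Borel; see
\cite{CMU20,CT21}. Pelayo-G\'omez \cite{PG26} recently gave a counterexample
of unbounded degree. The bounded-degree question \cite{KM20},
\cite[Problem~9.7]{GV25} was left open for every degree bound greater than
two. We answer it for all of them.

\begin{maintheorem}\label{thm:threshold}
Every Borel graph of maximum degree at most four has a Borel unfriendly
colouring. For every $d\ge5$, there is a hyperfinite $d$-regular Borel forest
with no Borel unfriendly colouring.
\end{maintheorem}

Earlier positive results need an extra hypothesis or discard a negligible
set. Conley and Tamuz \cite{CT21} find Borel unfriendly colourings under
bounded degree and subexponential growth. They also find colourings that are
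unfriendly almost everywhere, either when the graph preserves a probability
of finite average degree, or when the degree is bounded and the edge cocycle
is close to $1$. For locally finite forests of minimum degree at least two,
Conley, Marks and Unger \cite[Theorem~1.7]{CMU20} obtain Baire measurable
solutions, and measurable ones in the hyperfinite case. The result closest to
the first half of Theorem~\ref{thm:threshold} is \cite[Theorem~C]{PG26}:
\emph{a Borel graph of maximum degree at most four has a Borel unfriendly
colouring if each of its components contains a cycle or a vertex of degree at
most two}.

What remains is a problem about forests, which we solve in all degrees.
Following \cite{BHL+19}, call a two-colouring of a graph of minimum degree at
least $k$ \emph{$k$-partial} if each vertex has at least $k$ neighbours of
the opposite colour.

\begin{maintheorem}\label{thm:partial}
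\leavevmode
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item Every locally finite Borel forest of minimum degree at least three has
  a Borel $2$-partial colouring.
\item For every $d\ge3$, there is a hyperfinite $d$-regular Borel forest with
  no Borel $3$-partial colouring.
\end{enumerate}
\end{maintheorem}

Theorem~\ref{thm:threshold} follows. In a Borel graph of maximum degree at
most four, the components that are trees with degrees in $\{3,4\}$ form an
invariant Borel set. On this set a $2$-partial colouring is unfriendly, and
on its complement we apply \cite[Theorem~C]{PG26}. In degree $d\ge5$, every
unfriendly colouring is $3$-partial.

By \cite{CMU20}, the forests in Theorem~\ref{thm:partial}(ii) do have Baire
measurable and measurable solutions. The example of \cite[Theorem~B]{PG26}
has neither. A second construction shows that these stronger obstructions
also occur in bounded degree.

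\begin{maintheorem}\label{thm:regularity}
There is a closed graph $G$ on a locally compact zero-dimensional Polish
space with the following properties.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item The maximum degree is less than $2^{42}$, the graph is hyperfinite, and
  its components are one-ended.
\item No Baire measurable colouring is unfriendly at comeager many vertices.
\item For some quasi-invariant Borel probability $\nu$, no $\nu$-measurable
  colouring is unfriendly at $\nu$-almost every vertex.
\end{enumerate}
\end{maintheorem}

The measure in (iii) cannot be invariant, by \cite[Theorem~1]{CT21}. Whether
that theorem needs its hypothesis of finite average degree was also left open
in \cite{PG26}. It does.

\begin{maintheorem}\label{thm:pmp}
There is a locally finite hyperfinite Borel graph with an invariant Borel
probability for which no measurable colouring is unfriendly almost
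everywhere.
\end{maintheorem}

As in \cite{PG26}, our counterexamples transmit a sign down a one-ended tree
and end in a parity contradiction. The new point is that the sign need not be
well defined at every node. It is enough that it be defined at one child of
every node. For Theorem~\ref{thm:partial}(ii), we obtain this from winning
strategies, using the determinacy method of Marks \cite{Ma16} in a setting
adapted from Brandt et al.\ \cite{BCG+24}. Hyperfinite examples were first
produced by this method in \cite{CJM+20}. Our games are played on many trees
at once, and infinitely many strategies are then combined. For
Theorem~\ref{thm:regularity}, towers of expanders replace the strategies.
For Theorem~\ref{thm:partial}(i), we repeatedly flip finite properly coloured
clusters. If this process converges, it produces infinite properly coloured
sets. If it diverges, its history lets us construct disjoint rays. Either
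outcome makes the local recolouring of \cite{CT21} converge.

Section~\ref{sec:parity} contains the parity obstruction.
Section~\ref{sec:games} proves Theorem~\ref{thm:partial}(ii), and
Section~\ref{sec:regularity} proves Theorems~\ref{thm:regularity}
and~\ref{thm:pmp}. The positive result is proved in
Section~\ref{sec:positive}, which can be read on its own.
Section~\ref{sec:scope} records what is still open.

\subsection*{Conventions}

Graphs are simple, and colourings take values in $\sgns$ unless stated
otherwise. A Borel graph is \emph{hyperfinite} if its connectedness relation
is an increasing union of Borel equivalence relations with finite classes.
Invariance and quasi-invariance of measures refer to this relation, and
measures are completed. Choices from finite sets are made with a fixed Borel
linear order. We use the fact that a locally finite Borel graph has a Borel
proper colouring by natural numbers \cite{KST99}. The \emph{half-tree beyond}
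an edge $vu$ of a tree is the component of $u$ after that edge is deleted.

\section{Splitting signals and their parity obstruction}\label{sec:parity}

For $t\in\N$, let $K_t$ be a finite set and let
$\epsilon_t\colon K_t\to\sgns$ be onto. Give
\[
  X_t=\prod_{s\ge t}K_s
\]
the product topology and the uniform product measure $\mu_t$. Points of $X_t$
are \emph{nodes of level $t$}. The \emph{children} of $u\in X_{t+1}$ are the
concatenations $ku\in X_t$ with $k\in K_t$. This makes the set of all nodes a
forest of one-ended trees. Images and preimages of meager sets under the
parent map are meager, and the same holds for null sets.

\begin{definition}
A sequence of maps $\beta_t\colon X_t\to\{-1,0,1\}$ \emph{splits at}
$u\in X_{t+1}$ if
\begin{enumerate}[label=\textup{(S\arabic*)},leftmargin=*]
\item whenever $\beta_{t+1}(u)\ne0$, we have
  $\beta_t(ku)=\epsilon_t(k)\beta_{t+1}(u)$ for all $k\in K_t$;
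\item $\beta_t(ku)\ne0$ for at least one $k\in K_t$.
\end{enumerate}
\end{definition}

\begin{lemma}[Parity obstruction]\label{lem:parity}
No sequence of Baire measurable maps splits at comeager many nodes of each
positive level. If the sizes $|K_t|$ are bounded, no sequence of measurable
maps splits at almost all nodes of each positive level.
\end{lemma}

\begin{proof}
Suppose that $(\beta_t)$ is such a sequence. The trees containing an
exceptional node form a meager, respectively null, set, which we ignore. For
$w\in K_t\times\dots\times K_{s-1}$, let $\epsilon(w)$ be the product of the
signs of its entries. Iterating (S1) gives
\begin{equation}\label{eq:iterate}
  \beta_s(u)\in\{0,\ \epsilon(w)\beta_t(wu)\}\qquad(u\in X_s).
\end{equation}

Consider category first. If $\{\beta_t=0\}$ is nonmeager, it is comeager in
some cylinder $[w]$. By \eqref{eq:iterate}, $\beta_s$ then vanishes on a
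comeager set, contrary to (S2). So every $\beta_t$ is generically nonzero.
Now $\beta_0$ is generically constant on some cylinder, and
\eqref{eq:iterate} makes some $\beta_s$ generically constant on $X_s$. This
contradicts (S1), because $\epsilon_s$ is onto.

For measure, let $N$ bound the sizes $|K_t|$. By (S2),
$\mu_s\{\beta_s=0\}\le1-1/N$ for all $s$. If $\{\beta_t=0\}$ were not null,
it would have relative measure greater than $1-1/N$ in some cylinder, and
\eqref{eq:iterate} would violate this bound. So every $\beta_t$ is nonzero
almost everywhere. By (S1), $\beta_s$ takes each value on a set of measure at
most $1-1/N$. But $\beta_0$ is constant on more than this proportion of some
cylinder, and \eqref{eq:iterate} again gives a contradiction.
\end{proof}

\section{Games forcing a counterexample in degree five}\label{sec:games}

We prove Theorem~\ref{thm:partial}(ii). Fix $d\ge3$.

\subsection{The forest}

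Let $\Lambda$ be the free product of groups of order two with generators
$s_{i,n}$, for $1\le i\le d$ and $n\in\N$. Its Cayley graph is a tree, and we
say that the edge $\{g,gs_{i,n}\}$ has \emph{type} $i$ and \emph{index} $n$.
A subtree is \emph{full} if each of its vertices meets exactly one of its
edges of each type. A full subtree through a given vertex $g$ is specified by
choosing, arbitrarily, the indices of its edges outwards from $g$. The
\emph{depth} of an edge from $g$ is the distance from $g$ to its farther
endpoint.

Let $\Lambda$ act on $2^\Lambda$ by $(g\omega)(h)=\omega(g^{-1}h)$. This
action is free on a dense $G_\delta$ set, and every countable Borel
equivalence relation on a Polish space is hyperfinite on an invariant
comeager Borel set \cite[Theorem~12.1]{KM04}. Fix an invariant comeager Borel
set $C\subseteq2^\Lambda$ on which the action is free and has a hyperfinite
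orbit relation.

The vertices of $G_d$ are the pairs $(\omega,\tau)$, where $\omega\in C$ and
$\tau$ is a full subtree through $1$. Join $(\omega,\tau)$ to
$(s\omega,s\tau)$ for each of the $d$ generators $s$ that lie in $\tau$. By
freeness, for any $\omega\in C$ and any full subtree $\tau$, the map
$g\mapsto(g^{-1}\omega,g^{-1}\tau)$ is an isomorphism from $\tau$ onto a
component of $G_d$. Hence $G_d$ is a $d$-regular Borel forest. The projection
to $C$ is injective on each component. Pulling back finite Borel
subrelations from $C$ therefore shows that $G_d$ is hyperfinite.

Suppose, for a contradiction, that $c$ is a Borel $3$-partial colouring of
$G_d$. Extend it by the value $1$ to pairs with $\omega\notin C$. Given
$\omega$ and a full subtree $\tau$, call $c(g^{-1}\omega,g^{-1}\tau)$ the
\emph{colour of $g$ in $\tau$}. For $\omega\in C$ we have the rule
\begin{equation}\label{eq:gate}
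  \text{if $d-2$ neighbours of $g$ in $\tau$ have colour $b$, then $g$ has
  colour $-b$.}
\end{equation}

\subsection{The games}

A \emph{port} is a pair $(g,i)$ consisting of a vertex of $\Lambda$ and a
type. A \emph{wire} at $(g,i)$ is a full subtree through $g$ built by two
players. The \emph{receiver} chooses the indices in the branch that begins
with the edge of type $i$ at $g$. The \emph{sender} chooses those in the
other $d-1$ branches. The \emph{signal} of the wire is the colour of $g$ in
the resulting subtree.

For $\omega\in2^\Lambda$, $M\ge1$, a port $(g,i)$ and $a\in\sgns$, the game
$\Gamma_\omega(M,g,i,a)$ has $2M+1$ separately built wires
\[
  x,\qquad y_1,\dots,y_M,\qquad z_1,\dots,z_M.
\]
Player~I sends on $x$ and the $y_j$, and Player~II sends on the $z_j$. The
port of $x$ is $(g,i)$. In round $0$, Player~I chooses the ports of the
$z_j$, and then Player~II chooses those of the $y_j$. In round $n\ge1$, first
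II and then I choose the indices of their edges of depth $n$ on all wires.
We write $x$, $y=(y_j)$ and $z=(z_j)$ also for the signals, and $y\equiv b$
means that every $y_j$ equals $b$. Player~I wins if both of the following
hold:
\begin{enumerate}[label=\textup{(W\arabic*)},leftmargin=*]
\item for each $b\in\sgns$, if $z\equiv b$, then $x=b$ and $y\equiv b$;
\item $x=a$, or $y$ is constant.
\end{enumerate}
If II wins a play that satisfies (W2), then (W1) fails in it. Every play won
by II therefore satisfies:
\begin{enumerate}[label=\textup{(W\arabic*)},leftmargin=*,start=3]
\item for each $b\in\sgns$, if $x=b$ and $y\equiv b$, then $z\equiv-b$;
\item if $x=a$, then $z$ is constant.
\end{enumerate}
These games have countably many positions and Borel payoff, so they are
determined \cite{Ma75}.

\begin{lemma}\label{lem:alternative}
There is $\omega\in C$ such that, for every $M$, one of the following holds.
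\begin{enumerate}[label=\textup{(\Alph*)},leftmargin=*]
\item For some types $i\ne j$, Player~II has winning strategies in both
  $\Gamma_\omega(M,1,i,1)$ and $\Gamma_\omega(M,1,j,-1)$.
\item There are $a\in\sgns$ and at least $d-1$ types $i$ with the following
  property: for every $g\in\Lambda$, Player~I has a winning strategy in
  $\Gamma_\omega(M,gs_{i,n},i,a)$ for some $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $W(M,i,a)$ be the set of $\omega$ for which I has a winning strategy in
$\Gamma_\omega(M,1,i,a)$. By translation, I has one in
$\Gamma_\omega(M,g,i,a)$ exactly when $g^{-1}\omega\in W(M,i,a)$. For a game
on a countable set whose payoff is Borel jointly in the play and in a
parameter from a Polish space, the set of parameters for which I has a
winning strategy has the Baire property \cite[Section~2]{BCG+24}; see also
\cite{Ke78}. Thus $W(M,i,a)$ is either meager or comeager in some nonempty
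basic open set $U$.

In the second case, the open set
$\{\omega:s_{i,n}\omega\in U\text{ for some }n\}$ is dense. Indeed, for any
basic open $V$ and all large $n$, the conditions $\omega\in V$ and
$s_{i,n}\omega\in U$ involve disjoint sets of coordinates. Hence comeager
many $\omega$ satisfy $s_{i,n}\omega\in W(M,i,a)$ for some $n$. Choose
$\omega\in C$ so that every translate $g^{-1}\omega$ has this property for
each nonmeager $W(M,i,a)$, and lies in none of the meager ones.

Fix $M$, and let $D_a$ be the set of types $i$ for which $W(M,i,a)$ is
meager. If there are distinct $i\in D_1$ and $j\in D_{-1}$, determinacy gives
(A). Otherwise $|D_a|\le1$ for some $a$. Since
$s_{i,n}g^{-1}=(gs_{i,n})^{-1}$, the types outside $D_a$ then satisfy (B).
\end{proof}

We fix this $\omega$ and drop it from the notation.

\subsection{Junctions and stages}

An \emph{input} is a vertex $g\in\Lambda$ together with a set of at most two
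\emph{reserved} types. A \emph{junction} of height $h\in\{2,3\}$ for this
input is a finite subtree of the Cayley graph, rooted at its \emph{centre}
$g$, such that:
\begin{itemize}[leftmargin=*]
\item all leaves are at distance $h$ from $g$, and every other vertex has
  $d-2$ children;
\item the edges at each vertex have distinct types, and no edge at $g$ has a
  reserved type.
\end{itemize}
Each leaf, together with the type of its edge, is a port. By
\eqref{eq:gate}, in every full subtree containing the junction,
\begin{equation}\label{eq:junction}
  \text{if all leaves have colour $b$, then the centre has colour $(-1)^hb$.}
\end{equation}

We define \emph{stages} $S_0,S_1,\dots$ recursively. A stage is a finite
family of games, each equipped with a winning strategy for one player, in
which round $0$ has been played according to that strategy. The wires on
which the strategies receive are grouped into a finite list of inputs, and
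their types are the reserved types. The wires on which the strategies send
are grouped into \emph{outlets}. The stage $S_0$ has no games and has one
input, the vertex $1$ with no reserved type.

Suppose that $S_t$ has $N$ inputs. A \emph{feed} for $S_t$ consists of one
junction of height $2$ and one of height $3$ for each input. Counted
separately for each junction, a feed has
\[
  M=N\bigl((d-2)^2+(d-2)^3\bigr)
\]
leaves. Each outlet of $S_{t+1}$ will consist of $M$ wires, placed at the
leaves of a feed for $S_t$. Apply Lemma~\ref{lem:alternative} to this $M$.

\emph{Case} (A). The stage $S_{t+1}$ consists of the two games in (A), with
winning strategies for II. In each of them, choose any feed and play its
leaves as the ports of the $z$-wires. These are the two outlets. The
strategies respond with $2M$ ports for the $y$-wires, and each of these is a
separate input. The two $x$-wires together form one further input, namely the
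vertex $1$ with reserved types $i$ and $j$. Put $\eta_t=-1$.

\emph{Case} (B). Choose a feed such that I has a winning strategy in
$\Gamma(M,g,i,a)$ for each of its leaves $(g,i)$. This is possible: at a
parent of leaves, at least $d-2$ of the types given by (B) differ from the
type of the edge towards the centre. The stage $S_{t+1}$ consists of these
$M$ games, with winning strategies for I. Their $x$-wires form one outlet.
The strategies choose $M^2$ ports for the $z$-wires, and each of these is a
separate input. In each game, choose any feed and play its leaves as the
ports of the $y$-wires. This gives $M$ further outlets. Put $\eta_t=1$.

\begin{lemma}\label{lem:stage}
Complete the games of $S_{t+1}$ according to their strategies, in such a way
that wires belonging to the same input have the same signal.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item If all inputs have signal $b$, then all wires of all outlets have
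  signal $\eta_tb$.
\item On at least one outlet, the signal is constant.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is (W3) in Case (A) and (W1) in Case (B). For (ii) in Case (A), the
common signal of the two $x$-wires equals the parameter $a$ of one of the two
games, and (W4) applies to that game. In Case (B), if none of the outlets
made of $y$-wires is constant, then (W2) gives $x=a$ in all $M$ games. The
outlet made of $x$-wires is then constant.
\end{proof}

\subsection{Playing all the games at once}

Let $K_t$ be the set of pairs $(o,h)$, where $o$ is an outlet of $S_{t+1}$
and $h\in\{2,3\}$, and put $\epsilon_t(o,h)=(-1)^h\eta_t$. Form the spaces
$X_t$ of Section~\ref{sec:parity}, and place a copy of $S_t$ at every node of
level $t$.

Consider a node $ku\in X_t$ with $k=(o,h)$. To each input of its stage,
assign a separate copy of the corresponding junction of height $h$ in the
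feed of $o$. Attach the wires of that input to the centre. Attach to the
leaves the corresponding wires of the outlet $o$ of the stage at $u$. Every
wire of every game is now attached to exactly one junction.

We extend each junction $J$ to a full subtree $\tau_J$. For a wire attached
to the centre, its strategy builds the branch of the reserved type. For a
wire attached to a leaf, its strategy builds the $d-1$ branches there that
contain no edge of $J$. All these branches are edge-disjoint from one another
and from $J$. Every remaining edge outside $J$ gets index $0$. On each wire
attached to $J$, the moves of the strategy's opponent are read off from
$\tau_J$.

This is a valid recursion on the rounds, carried out in all games
simultaneously. To move in round $n$, a strategy for I needs the opponent's
edges of depth at most $n$, and a strategy for II needs those of depth at
most $n-1$. Such an edge is either fixed in advance or built through another
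wire attached to the same junction, possibly a wire of the same game. If that
wire is attached at a different vertex, the edge has strictly smaller depth
on it, and so was chosen before round $n$. Two wires are attached at the same
vertex only when they are the $x$-wires of Case (A). Both strategies are then
for II, so once more the edges they need were chosen before round $n$.

Every play now follows its winning strategy, and each wire attached to $J$
produces the subtree $\tau_J$. By induction on $n$, the moves made at a node
in round $n$ depend on only finitely many coordinates of that node. The
subtrees $\tau_J$ therefore depend continuously on the node.

For $u\in X_t$, put $\beta_t(u)=b$ if all the junctions assigned to the
inputs at $u$ have centres of colour $b$ in their subtrees $\tau_J$.
Otherwise put $\beta_t(u)=0$. These maps are Borel. By \eqref{eq:junction},
parts (i) and (ii) of Lemma~\ref{lem:stage} give (S1) and (S2) at every node
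of positive level. This contradicts Lemma~\ref{lem:parity} and proves
Theorem~\ref{thm:partial}(ii). \qed

\section{Category and measure}\label{sec:regularity}

We use an observation from \cite{PG26}. If several vertices have the same
neighbourhood, and its size is odd, then any colouring unfriendly at these
vertices gives them all the same colour.

\subsection{Expander links}

For $q\ge3$ and $m\ge0$, there is a $q$-regular bipartite graph with $2^mq$
vertices on each side whose biadjacency matrix has second singular value at
most $2\sqrt{q-1}$ \cite[Theorem~5.5 and its proof]{MSS15}. In particular, it
is connected.

Let $4\le q\le|U|\le|V|$ be powers of two. To form a \emph{$q$-link} between
$U$ and $V$, divide $V$ into blocks of size $|U|$ and join each block to $U$
by such a graph. Vertices of $V$ then have $q$ neighbours in $U$, and
vertices of $U$ have $q|V|/|U|$ neighbours in $V$.

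Colour one side of the link by $\pm1$. For a vertex on the other side,
consider the difference between the mean colour of its neighbours and the
mean colour of the whole coloured side. The mean square of this difference is
at most $4/q$. For one block this is the singular value bound, and the
general case follows by convexity. By Chebyshev's inequality,
\begin{equation}\label{eq:sampling}
  \text{the difference is at most $0.01$ in absolute value, outside a
  fraction $4\cdot10^4/q$.}
\end{equation}
Put $D=2^{30}$. We use $q=D$ and $q=D/128$, for which this fraction is less
than $1/400$ and $1/200$, respectively.

\subsection{Towers}

A \emph{tower} of height $T\ge2$ has \emph{layers} $L_0,\dots,L_T$ with
$|L_j|=8^jD$, consecutive layers being joined by $D$-links. It has two more
features. First, one extra vertex is joined to all of $L_0$. Second, each
layer $L_j$ with $j\ge1$ is divided into pairs. For each pair $\{p,p'\}$, add
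a complete bipartite graph with new sides $A$ and $A'$ of size $D/2$, and
join $p$ to all of $A$ and $p'$ to all of $A'$.

\begin{lemma}\label{lem:tower}
Suppose that a tower lies in a larger graph, in which only the vertices of
$L_{T-1}\cup L_T$ have additional neighbours, and those of $L_{T-1}$ have at
most $D/128$ each. Let $c$ be unfriendly at every vertex of the tower, and
let $m_j$ be the mean of $(-1)^jc$ on $L_j$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item If $|m_T|\ge0.99$, then $|m_{T-1}|\ge0.99$, and $m_{T-1}$ has the same
  sign as $m_T$.
\item At most one $j$ has $|m_j|<0.02$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a pair $\{p,p'\}$, the vertices of $A$ have a common neighbourhood of odd
size, and so do those of $A'$. Each of these sets is thus monochromatic, and
\eqref{eq:unfriendly} forces their colours to differ. They contribute $D/2$
to the sum in \eqref{eq:unfriendly} at one of $p,p'$, and $-D/2$ at the
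other.

For $1\le j<T$, put $h_j=8m_{j+1}+m_{j-1}$. Dividing \eqref{eq:unfriendly} by
$D$, we get
\[
  (-1)^jc(v)\,\bigl(h_j+\theta(v)+\delta(v)\bigr)\ge0\qquad(v\in L_j),
\]
where $\theta$ equals $1/2$ on half of $L_j$ and $-1/2$ on the other half. By
\eqref{eq:sampling}, outside a fraction $1/200$ of $L_j$ the error satisfies
$|\delta(v)|\le0.08+0.01+1/128<0.1$. Consequently,
\begin{equation}\label{eq:response}
  h_j\ge0.6\ \Longrightarrow\ m_j\ge0.99,
  \qquad
  h_j\ge-0.4\ \Longrightarrow\ m_j\ge-0.01,
\end{equation}
and the same holds with $(h_j,m_j)$ replaced by $(-h_j,-m_j)$. Part (i)
follows, because $8\cdot0.99-1>0.6$.

The link between $L_0$ and $L_1$ is complete, so the vertices of $L_0$ have
the same $8D+1$ neighbours. Hence $m_0=\pm1$, and by symmetry we may assume
$m_0=1$. We claim that $m_j\ge-0.2$ for all $j$. Inequality
\eqref{eq:unfriendly} on $L_0$ gives $8Dm_1\ge-1$, which proves this for
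$j=1$. If it holds for some $1\le j<T$, then $h_j>-0.6$ by the symmetric form
of \eqref{eq:response}. So $8m_{j+1}>-1.6$, and the claim follows.

Let $j$ be least with $m_j<0.99$. If there is no such $j$, or if $j=T$, then
(ii) holds. Otherwise $h_j<0.6$, so $8m_{j+1}<0.6-0.99$ and $m_{j+1}<-0.02$.
Whenever $k<T$ and $m_k<-0.02$, we have $h_k<-0.4$ by \eqref{eq:response}.
The claim then gives $8m_{k+1}<-0.4+0.2$, so $m_{k+1}<-0.02$. By induction,
$m_k<-0.02$ for all $k>j$, which proves (ii).
\end{proof}

\subsection{The bounded-degree graph}

\begin{proof}[Proof of Theorem~\ref{thm:regularity}]
Take $K_t=\{0,1\}$, with $\epsilon_t(0)=-1$ and $\epsilon_t(1)=1$. Let $V_t$
be the vertex set of a fixed tower of height $6t+2$. The vertex set of $G$ is
the topological disjoint union of the spaces $X_t\times V_t$, and each
$\{u\}\times V_t$ carries a copy of that tower.

Suppose that the tower at $u$ has height $T$ and that $ku$ is a child of $u$.
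Join the top layer of the tower at $ku$ to the layer $L_{T-k}$ at $u$ by a
$(D/128)$-link, chosen depending only on $T$ and $k$. The second of these
layers is $8^6$ or $8^5$ times as large as the first. So a vertex in a top
layer has between $256D$ and $2^{41}$ neighbours in the parent tower, and
fewer than $2D$ other neighbours. All other vertices have degree less than
$10D$.

The maximum degree is therefore less than $2^{42}$. Between any two sets
$X_t\times\{v\}$ and $X_s\times\{v'\}$, the edges are given by the identity
or by a map $u\mapsto ku$, or there are none. Hence $G$ is closed. Each
component consists of finite connected towers arranged along a one-ended
tree, and so is one-ended. For each $n$, the towers at a node of level $n$
and at its descendants form a finite set. Taking these sets as classes, with
singletons elsewhere, shows that $G$ is hyperfinite.

Give $X_t\times V_t$ mass $2^{-t-1}$, distributed as the product of $\mu_t$
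and the uniform measure on $V_t$. The resulting probability $\nu$ is
quasi-invariant, by the description of the edges.

Let $c$ be a colouring. For a node $ku\in X_t$, consider the mean of $c$ on
the layer at $u$ to which the tower at $ku$ is linked. Let $\beta_t(ku)$ be
the sign of this mean if its absolute value is at least $0.02$, and let it be
$0$ otherwise. We claim that $(\beta_t)$ splits at $u\in X_{t+1}$ whenever
$c$ is unfriendly at all vertices of the tower at $u$.

Condition (S2) is immediate from Lemma~\ref{lem:tower}(ii). For (S1), suppose
that $\beta_{t+1}(u)=b\ne0$. By \eqref{eq:sampling}, for all but a fraction
$1/200$ of the top layer at $u$, the sum of $bc$ over the neighbours in the
parent tower is at least $0.01\cdot256D>2D$. These vertices have colour $-b$.
Thus $\beta_t(0u)=-b$, and Lemma~\ref{lem:tower}(i) gives $\beta_t(1u)=b$.
This proves the claim.

If $c$ is Baire measurable and generically unfriendly, then the maps
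$\beta_t$ are Baire measurable and split at comeager many nodes, since towers
are finite. The corresponding statement holds for $\nu$.
Lemma~\ref{lem:parity} now proves (ii) and (iii).
\end{proof}

\subsection{An invariant probability}

The next construction is a variant of the fibre construction of \cite{PG26},
with fibres that grow more slowly than the tree branches.

\begin{proof}[Proof of Theorem~\ref{thm:pmp}]
Take $K_t=\{1,\dots,10\}$ and $\epsilon_t(k)=(-1)^k$. Over each node
$u\in X_t$, place an independent set $F_u$ of $9^t$ vertices. Let
$v=ku\in X_t$. If $k$ is odd, join $F_v$ completely to $F_u$. If $k$ is even,
add an independent set $R_v$ of $3\cdot9^t$ vertices, and join it completely
to both $F_v$ and $F_u$. The graph is locally finite, and it is hyperfinite
for the same reason as before.

Equip the vertices over $X_t$ with the measure $10^{-t}\mu_t$ times counting
measure on the fibres. The maps $u\mapsto ku$ carry $10^{-t-1}\mu_{t+1}$ to a
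restriction of $10^{-t}\mu_t$, so this measure is invariant. Its total mass
is $\sum_t\frac52(9/10)^t<\infty$, and we normalize it.

For $v\in X_t$, the vertices of $F_v$ have the same neighbours. Of these,
$9^{t+1}$ or $3\cdot9^t$ lie towards the parent, and $20\cdot9^{t-1}$ lie
towards the children (none if $t=0$). The total is odd, so a colouring that
is unfriendly on a component is constant on each $F_v$ in that component. At
every vertex of $F_v$ or $R_v$, the neighbours towards the parent form a
strict majority. Hence $R_{ku}$ has the colour opposite to $F_u$ when $k$ is
even, and in all cases the colour of $F_{ku}$ is $(-1)^k$ times that of
$F_u$.

A measurable colouring that is unfriendly almost everywhere is unfriendly on
the whole component of almost every vertex. Letting $\beta_t(v)$ be the
colour of the first vertex of $F_v$, we contradict Lemma~\ref{lem:parity}.
\end{proof}

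\section{A positive theorem for forests}\label{sec:positive}

We prove Theorem~\ref{thm:partial}(i). Let $H$ be a locally finite Borel
forest of minimum degree at least three. The \emph{clusters} of a colouring
are the components of the spanning subgraph formed by its bichromatic edges.
Fix a sequence $(i_n)$ that takes each natural number infinitely often.

\subsection{Stabilization from infinite clusters}

The first lemma uses the recolouring of \cite{CT21}. Its convergence proof
extends the counting argument of \cite{PG26} from finite subgraphs to
infinite ones.

\begin{lemma}\label{lem:suffice}
Suppose that $H$ has a Borel subgraph $F$ which meets every component of $H$,
has only infinite components, and has a Borel proper two-colouring. Then $H$
has a Borel $2$-partial colouring.
\end{lemma}

\begin{proof}
Extend the colouring of $F$ by induction on the distance to $V(F)$. Each new
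vertex chooses a neighbour closer to $V(F)$ and takes the opposite colour.
Every cluster of the resulting Borel colouring $c_0$ is infinite.

Each edge $vu$ begins a ray with only finitely many $c_0$-monochromatic
edges. If the half-tree beyond $vu$ contains no monochromatic edge, any ray
will do. If it contains one, the cluster of the farther endpoint lies beyond
that edge, and it contains a ray by K\H{o}nig's lemma.

Let $\gamma\colon V(H)\to\N$ be a Borel proper colouring. Obtain $c_{n+1}$
from $c_n$ by flipping every vertex that has $\gamma$-value $i_n$ and at most
one neighbour of the opposite colour.

Fix $v$, and let $Q$ be the union of three rays as above, beginning with
different edges at $v$. A vertex of $Q$ that is about to flip meets at least
two edges of $Q$, of which at most one is bichromatic. Its flip therefore
does not increase the number of monochromatic edges in $Q$, and a flip of $v$
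strictly decreases it. Vertices flipped together are nonadjacent, so their
effects add. The number is finite at the start, so $v$ flips only finitely
often.

The colourings $c_n$ thus converge pointwise to a Borel colouring. If a
vertex had at most one opposite neighbour in the limit, it would flip again
after it and its neighbours had stabilized. So the limit is $2$-partial.
\end{proof}

\subsection{Flipping finite clusters}

An \emph{exit} of a set of vertices is an edge with exactly one endpoint in
the set. Call a Borel family of finite connected sets, called \emph{pieces},
a \emph{nest} if
\begin{itemize}[leftmargin=*]
\item any two pieces are disjoint or comparable under inclusion;
\item no edge is an exit of two different pieces;
\item every vertex lies in infinitely many pieces.
\end{itemize}
This is a weak form of the notion of toast from Borel combinatorics. The
boundaries of different pieces are required to be disjoint, but not far
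apart.

\begin{lemma}\label{lem:dichotomy}
The vertex set of $H$ is the disjoint union of two invariant Borel sets, one
satisfying the hypothesis of Lemma~\ref{lem:suffice} and the other carrying a
nest.
\end{lemma}

\begin{proof}
Choose a Borel map $\chi$ from finite connected sets to $\N$ that gives
different values to distinct sets at distance at most one. Such a map exists
because, among sets of any fixed size, this relation is a locally finite
Borel graph. Start with a constant colouring. At step $n$, flip all the
vertices of every finite cluster with $\chi$-value $i_n$.

All exits of a cluster are monochromatic, and clusters flipped together are
nonadjacent. So a step makes the exits of the flipped clusters bichromatic
and changes the status of no other edge. The bichromatic subgraphs therefore
increase. Let $F$ be their union. A finite component of $F$ would be a
cluster at all late steps, and would then be flipped and grow. Hence all
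components of $F$ are infinite.

Let $U$ be the Borel set of vertices that flip only finitely often. Once an
edge is bichromatic, its endpoints always flip together. So $U$ is a union of
components of $F$, and the limit colouring is proper on
$F\upharpoonright U$. The components of $H$ that meet $U$ thus satisfy the
hypothesis of Lemma~\ref{lem:suffice}.

On the other components, take as pieces the clusters that are flipped at some
step. Any two are disjoint or comparable, because clusters only merge. An
edge becomes bichromatic at most once, so it is an exit of at most one piece.
Every vertex flips infinitely often and no set is flipped twice, so every
vertex lies in infinitely many pieces.
\end{proof}

\subsection{Disjoint rays from a nest}

\begin{lemma}\label{lem:rays}
If $H$ carries a nest, then it has a Borel family of pairwise disjoint rays
that meets every component.
\end{lemma}

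\begin{proof}
For a piece $P$, let $P^+$ be the least piece strictly containing it. Its
\emph{shell} $\sh(P)$ is the set of vertices of $P$ that lie in no smaller
piece. The shells partition $V(H)$. Since different pieces share no exit,
each exit of $P$ joins $\sh(P)$ to $\sh(P^+)$. Every edge that does not lie
within one shell is an exit of some piece.

Choose $r(P)\in\sh(P)$ in a Borel way, and let $e(P)\in\sh(P)$ be the vertex
of $P$ nearest to $r(P^+)$. Define a partial Borel map $f$ on each shell
$\sh(P)$ by
\[
  f(v)=
  \begin{cases}
    \text{the neighbour of $v$ towards $r(P^+)$},&v=e(P),\\
    \text{the neighbour of $v$ towards $r(P)$},&v\notin\{e(P),r(P)\}.
  \end{cases}
\]
It is undefined at $r(P)$ when $r(P)\ne e(P)$.

No edge $uv$ has both $f(u)=v$ and $f(v)=u$. This is clear within a shell.
Suppose that $u\in\sh(P)$, $v\in\sh(P^+)$ and $f(u)=v$. Then $u=e(P)$, so $u$
is farther from $r(P^+)$ than $v$ is. But $f(v)$, if defined, is closer to
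$r(P^+)$ than $v$ or lies outside $P^+$.

An \emph{escape path} of $P$ is a simple path $v_0,\dots,v_k$ whose only
vertex outside $P$ is $v_k$, and such that $f(v_j)=v_{j-1}$ whenever $0<j<k$
and $v_j\ne e(P)$.

\smallskip
\emph{Claim 1. If $v\in\sh(P)$, every edge $vu$ pointing away from $r(P)$
begins an escape path of $P$.}

We use induction on $|P|$ and, for fixed $P$, downward induction on the
distance from $v$ to $r(P)$. Note that every vertex has at least two edges
pointing away from $r(P)$. If $u\notin P$, there is nothing to prove. If
$u\in\sh(P)$, then $f(u)=v$ unless $u=e(P)$, and we continue from $u$ by
induction.

Otherwise $u$ lies in a piece $Q$ with $Q^+=P$. Then $u=e(Q)$ and $f(u)=v$.
By the claim for $Q$, two escape paths of $Q$ leave $u$ along different
edges. They end with different exits of $Q$, so one of them avoids the edge
$uv$. This path moves away from $r(P)$ and does not return to $e(Q)$. It ends
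with an edge $ww'$, where $w'\in\sh(P)$ and $f(w')=w$ unless $w'=e(P)$. We
continue from $w'$ by induction, which proves the claim.

\smallskip
Call $v$ \emph{live} if there is a sequence $v=v_0,v_1,\dots$ with
$f(v_{j+1})=v_j$ for all $j$. Such a sequence never backtracks, so it is a
ray. The set $L$ of live vertices is Borel, by K\H{o}nig's lemma.

\smallskip
\emph{Claim 2. If two escape paths of $P$ leave $v$ along different edges and
both avoid $e(P)$, then $v$ is live.}

The two paths end with different exits of $P$. The half-trees beyond these
exits are disjoint, so one of them, say the one beyond $wv'$, does not
contain $e(P^+)$. Since $w\ne e(P)$, the edge $wv'$ points away from
$r(P^+)$. As $v'\in\sh(P^+)$ and $v'\ne e(P^+)$, we get $f(v')=w$. Thus $f$
maps each vertex after $v$ on the chosen path to its predecessor.

By Claim~1, two escape paths of $P^+$ leave $v'$ along different edges
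pointing away from $r(P^+)$. They stay in the same half-tree, so they avoid
$e(P^+)$. The hypothesis therefore holds again for $v'$ and $P^+$. Iterating
and concatenating the chosen paths proves the claim.

\smallskip
For $v\in L$, choose $g(v)\in L$ with $f(g(v))=v$ in a Borel way. The map $g$
is injective, so the rays $v,g(v),g^2(v),\dots$ with $v\in L\setminus g(L)$
are pairwise disjoint. It remains to find a point of $L\setminus g(L)$ in
each component.

Suppose that some piece $P$ in the component has $r(P)\ne e(P)$. By Claim~1,
three escape paths leave $r(P)$ along different edges, and at least two of
them avoid $e(P)$. So $r(P)$ is live by Claim~2. It is not in $g(L)$, because
$f$ is undefined there.

Otherwise $r(P)=e(P)$ for every piece in the component. The path from any
vertex of $P$ to $r(P^+)$ then passes through $r(P)$. Hence, for each vertex
$v$, the edge from $v$ to $f(v)$ points towards $r(P)$ for all sufficiently
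large pieces $P$ containing $v$. It follows that every neighbour of $v$ other
than $f(v)$ is mapped to $v$ by $f$. So every vertex is live and has at least
two preimages, of which only one is in $g(L)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:partial}\textup{(i)}]
Divide $H$ into the two parts of Lemma~\ref{lem:dichotomy}. On the part
carrying a nest, colour each ray from Lemma~\ref{lem:rays} by the parity of
the distance to its initial vertex. Both parts now satisfy the hypothesis of
Lemma~\ref{lem:suffice}.
\end{proof}

\section{Scope and remaining questions}\label{sec:scope}

\subsection{The role of the degree bound}

Case (A) of Section~\ref{sec:games} uses a vertex that leaves two of its
edges to strategies while its other neighbours can still dictate its colour.
For unfriendly colourings this requires $d-2>d/2$, that is, $d\ge5$.
Lemma~\ref{lem:suffice} uses the complementary fact: in degrees three and
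four, a vertex violating \eqref{eq:unfriendly} has at most one neighbour of
the opposite colour.

The edge types make $G_d$ the Schreier graph of a free Borel action of
$(\mathbb Z/2)^{*d}$. Every free Borel action of a countably infinite group
maps equivariantly, in a Borel way, to the free part of its shift on two
symbols \cite{ST16}. The standard graph on the free part of the shift of
$(\mathbb Z/2)^{*d}$ therefore has a Borel unfriendly colouring for $d=3,4$
and has none for $d\ge5$.

\subsection{The Baire and measurable thresholds}

We have not determined the least maximum degree of a counterexample for Baire
measurable or for measurable colourings. By Theorems~\ref{thm:threshold}
and~\ref{thm:regularity}, both numbers are at least $5$ and less than
$2^{42}$. We made no attempt to optimize the upper bound. Unlike the example
of \cite{PG26}, the graph of Theorem~\ref{thm:regularity} has odd cycles, and
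we do not know whether it can be replaced by one with bipartite components.

\end{document}
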